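\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{claim*}{Claim}
\newtheorem{conjecture}{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathrm H}
\newcommand{\II}{\mathrm I}
\newcommand{\one}{\mathbf 1}
\newcommand{\df}{\operatorname{def}}
\title{Almost regular induced subgraphs of superlogarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By Ramsey's theorem, every $n$-vertex graph has a regular induced subgraph on $\Omega(\log n)$ vertices. Erd\H os, Fajtlowicz and Staton conjectured that there is always one on $\omega(\log n)$ vertices. We prove this up to an additive error of one in the degrees: every $n$-vertex graph has an induced subgraph on $\omega(\log n)$ vertices whose degrees differ by at most one. The remaining error comes from parity alone. We obtain an exactly regular subgraph unless the graph contains a large bipartite piece which is close to having rank $O(\log n)$ over $\mathbb F_2$.

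The proof combines a tilted random process, an absorbing structure, and an inverse theorem of Littlewood--Offord type which we derive from the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}

Call an $n$-vertex graph \emph{$C$-Ramsey} if it has no clique or independent set of size $C\log n$. Such graphs are expected to be as rich in induced subgraphs as random graphs are. Kwan, Sudakov and Tran~\cite{KST} proposed to measure this through the distribution of the number of edges in a random vertex subset. Their question was answered by Kwan, Sah, Sauermann and Sawhney~\cite{KSSS}, who also deduced the Erd\H os--McKay conjecture: the number of edges of an induced subgraph can be prescribed exactly.

Much less is known if one wants to prescribe all the degrees at once. Let $F(n)$ be the largest integer such that every $n$-vertex graph has a regular induced subgraph on at least $F(n)$ vertices. Cliques and independent sets show that $F(n)=\Omega(\log n)$. The following conjecture of Erd\H os, Fajtlowicz and Staton (see \cite{Erd,AKS}) asserts that Ramsey graphs are rich in this sense too.

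\begin{conjecture}\label{conj}
$F(n)/\log n\to\infty$.
\end{conjecture}

The known upper bounds on $F(n)$ are of order about $\sqrt n$; see \cite{AKS}, and \cite{Lev} for a recent discussion. Random graphs have regular induced subgraphs of order $n^{2/3}$~\cite{KSW}. The closest earlier work for general graphs is that of Alon, Krivelevich and Sudakov~\cite{AKS}, who found induced subgraphs of order $n^{c(\varepsilon)}$ whose degrees differ by a \emph{factor} of at most $1+\varepsilon$. We know of no previous superlogarithmic bound for degrees differing by an additive constant. Our main result is as follows.

\begin{thm}\label{thm:main}
For every $K_0$, every sufficiently large $n$-vertex graph has an induced subgraph on at least $K_0\log n$ vertices in which the maximum and minimum degrees differ by at most one.
\end{thm}

We do not prove Conjecture~\ref{conj} in full. However, our argument shows that a counterexample would need a specific algebraic structure.

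\begin{thm}\label{thm:exact}
For all $K_0,\xi>0$ there is $C$ such that every sufficiently large $n$-vertex graph has one of the following.
\begin{enumerate}
\item A regular induced subgraph on at least $K_0\log n$ vertices.
\item Two vertex sets of size at least $n^{1-\xi}$, with edge density in $[1/C,1-1/C]$ between them, whose bipartite adjacency matrix agrees in all but a $\xi$-fraction of its entries with a matrix of rank at most $C\log n$ over $\mathbb F_2$.
\end{enumerate}
\end{thm}

We prove both theorems in Section~\ref{sec:finish}.

\subsection{Discussion and main ideas of the proofs}

Pr\"omel and R\"odl~\cite{PR} showed that a $C$-Ramsey graph induces every graph on $c\log n$ vertices, for some small $c=c(C)$. This kind of greedy embedding cannot reach $k=K\log n$ vertices when $K$ is large. The last vertex would need a prescribed neighbourhood among $k-1$ others, and only $n$ of the $2^{k-1}$ neighbourhoods are available.

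We therefore choose vertices jointly. Let $T$ be a set of about $k$ vertices, which we call \emph{rows}. A $j$-tuple $S$ of further vertices contributes the vector $(\deg(t,S))_{t\in T}$ to their degrees. There are $n^j$ tuples but only $n^{O(K\log j)}$ such vectors. So, for a large constant $j$, we can usually replace $S$ by many other tuples without affecting the rows outside a small group. Section~\ref{sec:flex} shows that this freedom lets us set the degrees inside the group, up to parity. The difficulty is to exclude conservation laws modulo $q\ge3$, and this is where additive combinatorics enters.

These replacements can only repair small errors. In Section~\ref{sec:process} we construct $T$ by a random process which brings all errors below $k^{0.04}$. Each vertex has little influence on the rest of the process, so almost all rows still behave like independent random vertices. The few that do not are deleted.

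Finally, we have little control over the degrees of the replacement vertices themselves. These are repaired by an absorbing structure, built in advance in Section~\ref{sec:cells}, whose settings make no difference to the rows.

\subsection{Notation}

Logarithms are natural. We write $A(u,v)$ for the adjacency indicator, and $\deg(v,S)=\sum_{s\in S}A(v,s)$ for a set or sequence $S$. For vertex sets $X,Y$, let $d(X,Y)$ be the probability that independent uniform $x\in X$ and $y\in Y$ are adjacent, and let $d(x,Y)=d(\{x\},Y)$. Asymptotics are as $n\to\infty$. Implied constants may depend on $K_0$ and $\xi$, and each $o(1)$ is uniform over the objects under consideration. We assume $K_0\ge1$ and $\xi\le1/2$.

\section{Tools}

\subsection{Richness}

The following lemma is a variant of those in \cite{PR,KS,KSSS}.

\begin{lem}\label{lem:rich}
There are $\eta,\delta\in(0,\xi/10]$, depending only on $K_0,\xi$, with the following property. Every large $n_0$-vertex $K_0$-Ramsey graph has an induced subgraph on $n\ge n_0^{1-\xi/2}$ vertices in which $\eta\le d(X,Y)\le1-\eta$ whenever $|X|,|Y|\ge n^{1-\delta}$.
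\end{lem}

\begin{proof}
Let $\eta$ be small, $h=\lceil1/\eta\rceil$ and $\delta=\xi/(10h)$, and suppose the conclusion fails. Starting with the whole vertex set $V_0$, find $X_i,Y_i\subseteq V_{i-1}$ of size at least $|V_{i-1}|^{1-\delta}$ with density below $\eta$ or above $1-\eta$. In the first case let $V_i$ consist of the $y\in Y_i$ with $d(y,X_i)\le2\eta$, which form at least half of $Y_i$. Treat the second case symmetrically. We can do this $2h$ times with all sets of size at least $n_0^{1-\xi/2}$, and we may assume that the first case occurs $h$ times.

Sample $\lceil n_0^{1/4}\rceil$ vertices from each of these $h$ sets $X_i$. With positive probability they are distinct and span a graph of density at most $4\eta$. By the Erd\H os--Szemer\'edi theorem~\cite{ES}, a large $N$-vertex graph of density at most $\varepsilon<1/2$ has a clique or independent set of size $c\log N/(\varepsilon\log(1/\varepsilon))$, for an absolute constant $c>0$. For small $\eta$ this is a contradiction.
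\end{proof}

Cliques and independent sets are regular, so it suffices to work in the subgraph given by Lemma~\ref{lem:rich}. From now on it has vertex set $V$, with $|V|=n$ and uniform probability measure $\mu$. Put
\[K=2K_0,\qquad k=\lceil K\log n\rceil .\]
We need to find a suitable subgraph on at least $k-o(k)$ vertices.

\begin{fact}\label{fact}
If $\mu(X)\ge n^{-\delta}$, then all $t$ outside a set of measure $2n^{-\delta}$ satisfy $\eta\le d(t,X)\le 1-\eta$. If $F:V\to[0,n^{\delta/4}]$, then all $t$ outside a set of measure $2n^{-\delta}$ satisfy
\[\int_{N(t)}F\,d\mu\ \ge\ \eta\int F\,d\mu-n^{-\delta/2},\]
and the same inequality with $V\setminus N(t)$ in place of $N(t)$.
\end{fact}

\begin{proof}
If one of these inequalities fails on a set of measure $n^{-\delta}$, average it over that set. For the second statement, write $F=\int_0^\infty\one_{F>s}\,ds$. The layers of measure below $n^{-\delta}$ contribute at most $n^{-3\delta/4}$, and Lemma~\ref{lem:rich} applies to the others.
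\end{proof}

\subsection{An inverse theorem}

Write $\HH$ for entropy and $\II$ for mutual information. For random variables $X,Y$ in a finite abelian group $G$, let $d[X;Y]=\HH(X'-Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X',Y'$ are independent copies. Let $U_H$ be uniform on a subgroup $H$. We use two results.
\begin{itemize}
\item The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT2}: if $qG=0$, then some subgroup $H$ satisfies $d[X;U_H]=O_q(d[X;Y])$.
\item The entropic Balog--Szemer\'edi--Gowers lemma~\cite[Lemma A.2]{GGMT1}: for any $X,Y$ with sum $Z$,
\[\textstyle\sum_z\Pr(Z=z)\,d[(X|Z=z);(Y|Z=z)]\le3\II(X;Y)+2\HH(Z)-\HH(X)-\HH(Y).\]
\end{itemize}
Since $\HH(X)\le\HH(X-U_H)=\HH(X\bmod H)+\log|H|$ for independent $X,U_H$, we also have
\begin{equation}\label{eq:dist}
\HH(X\bmod H)\le2d[X;U_H],\qquad\log|H|\le\HH(X)+2d[X;U_H].
\end{equation}

\begin{lem}\label{lem:inverse}
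Let $qG=0$, let $\phi:\Omega\to G$ be a map from a finite set, and let $j$ be large. Suppose that $\sum_i\phi(x_i)$ is constant on a subset of $\Omega^j$ of density at least $e^{-\kappa}$. Then, for some $\kappa'=O_q(\kappa/\sqrt{\log j})$, there are a subgroup $H$ with $\log|H|\le\kappa+\kappa'$ and an integer $l\ge\sqrt j$ such that $\sum_i\phi(x_i)$ is constant modulo $H$ on a subset of $\Omega^l$ of density at least $e^{-\kappa'}$.
\end{lem}

By fixing all but one coordinate, it follows that $\phi$ maps a subset of $\Omega$ of density at least $e^{-\kappa'}$ into one coset of $H$.

\begin{proof}
Let $(x_1,\dots,x_j)$ be uniform on the given set. For $I\subseteq[j]$, put $\df(I)=|I|\log|\Omega|-\HH(x_I)$ and $\Sigma_I=\sum_{i\in I}\phi(x_i)$. Then $\df([j])\le\kappa$, and for disjoint $I,I'$ we have
\[\df(I\cup I')=\df(I)+\df(I')+\II(x_I;x_{I'}).\]
So the average of $\df(I)$ over $l$-sets is at most $2\kappa l/j$. Also $\Sigma_I$ is a function both of $x_I$ and of $x_{[j]\setminus I}$, so $\HH(\Sigma_I)\le\kappa$.

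Let $h(l)$ be the average of $\HH(\Sigma_I)$ over $l$-sets, and let $\zeta=\kappa/\log j$. Some power of two $l\in[j^{1/2},j^{3/4}]$ has $h(2l)-h(l)\le O(\zeta)$. For disjoint $l$-sets $I,I'$, put
\[X=\Sigma_I,\qquad Y=\Sigma_{I'},\qquad Z=X+Y,\qquad\alpha=\df(I\cup I').\]
The quantities $\alpha$, $\HH(Z)-\HH(X)+\alpha$ and $\HH(Z)-\HH(Y)+\alpha$ are nonnegative and have averages $O(\zeta)$. Fix $I,I'$ for which all three are $O(\zeta)$.

The two quoted results give subgroups $H_z$ such that $d[(X|Z=z);U_{H_z}]$ is $O_q(\zeta)$ on average. By \eqref{eq:dist}, $\HH(X\bmod H_Z\mid Z)=O_q(\zeta)$ and $\E\log|H_Z|\le\kappa+O_q(\zeta)$. Moreover,
\[\II(x_I;Z)=\HH(Z)-\HH(Y|x_I)\le\HH(Z)-\HH(Y)+\alpha=O(\zeta).\]
Now condition on $Z$ and on $X\bmod H_Z$, and let $\Delta$ be $l\log|\Omega|$ minus the entropy of $x_I$ under the resulting distribution. We have shown that $\E\Delta=O_q(\zeta)$. Hence some outcome satisfies
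\[\log|H_Z|+\Delta\sqrt{\log j}\le\kappa+O_q(\kappa/\sqrt{\log j}).\]
For this outcome, the support of $x_I$ has density at least $e^{-\Delta}$, as required.
\end{proof}

\section{Flexible vertices}\label{sec:flex}

Let $C_j=2K\log(j+1)+3$ and $\theta=\log^{-5}n$. Call a family $\F\subseteq V^j$ \emph{thick} if $\mu^j(\F)\ge n^{-C_j}$. For a vertex $t$, let $P(t,\F)$ be the set of integers $x$ such that $\deg(t,S)=x$ for at least a $\theta$-fraction of $S\in\F$.

\begin{lem}\label{lem:range}
There is $j_0$ such that, for fixed $j\ge j_0$ and thick $\F\subseteq V^j$, all $t$ outside a set of measure $2n^{-\delta/2}$ satisfy $\min P(t,\F)\le j/4$ and $\max P(t,\F)\ge3j/4$.
\end{lem}

\begin{proof}
Suppose that the second inequality fails on a set $R$ with $\mu(R)\ge n^{-\delta/2}$; the first is symmetric. Then for at least half of the $S\in\F$, only an $O(\theta)$-fraction of $t\in R$ have $\deg(t,S)\ge3j/4$.

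Expose a uniform $S\in V^j$ one vertex at a time, starting with $R'=R$. If the next vertex $s$ has $d(s,R')\ge\eta$, replace $R'$ by $R'\cap N(s)$, and otherwise skip $s$. By Fact~\ref{fact}, each skip has conditional probability at most $2n^{-\delta}$. If there are at most $j/4$ skips, an $\eta^j$-fraction of $R$ has $\deg(t,S)\ge3j/4$. So $\mu^j(\F)\le2^{j+1}(2n^{-\delta})^{j/4}$, which contradicts thickness when $j$ is large.
\end{proof}

The last step in the next proof is a form of the approximate duality principle of \cite{BLR,BDL}.

\begin{lem}\label{lem:mod}
For each $q\ge3$ there is $j=j(q)\ge j_0$ such that, for thick $\F\subseteq V^j$, the vertices $t$ for which $P(t,\F)$ lies in one residue class modulo $q$ have measure less than $n^{-\delta/2}$. The same holds for $q=2$, unless the second alternative of Theorem~\ref{thm:exact} holds.
\end{lem}

\begin{proof}
Suppose that these vertices form a set $R$ with $\mu(R)\ge n^{-\delta/2}$. Sample a sequence $R_0$ of $\lceil\log^3n\rceil$ independent vertices from $R$, and let $\phi(v)=(A(t,v))_{t\in R_0}\in\ZZ_q^{R_0}$. With probability $1-o(1)$ the following both hold, where $C=C(j,q,K)$ is a large constant.
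\begin{itemize}
\item The sum $\sum_{v\in S}\phi(v)$ is constant on at least half of $\F$. This is because $\theta|R_0|=o(1)$.
\item Every relation $A(t,y)\equiv\sum_{i\le s}\beta_iA(t,y_i)\pmod q$, with $s\le C\log n$, which holds for all $t\in R_0$, holds for all but a $(\log n)^{-1/2}$-fraction of $t\in R$. This follows from a union bound over the $\exp(O(\log^2n))$ possible relations.
\end{itemize}
Apply Lemma~\ref{lem:inverse} three times, each time in the quotient by the subgroup found so far. The parameter $\kappa$ starts at $O(K\log j\log n)$ and is multiplied by $O_q(1/\sqrt{\log j})$ each time. So, if $j$ is large, we get a set $Y$ with $\mu(Y)\ge n^{-\delta/4}$ such that $\phi(Y)$ generates a group of size $n^{O(1)}$. Choose $y_1,\dots,y_s\in Y$, with $s\le C\log n$, whose images generate this group. Each $y\in Y$ then has a vector $\beta(y)\in\ZZ_q^s$ such that
\[L(t,y):=\textstyle\sum_i\beta_i(y)A(t,y_i)\]
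equals $A(t,y)$ modulo $q$ for all but an $o(1)$-fraction of $t\in R$. For $q=2$, the sets $R$ and $Y$ give the second alternative of Theorem~\ref{thm:exact}.

Now let $q\ge3$. Suppose that $Y'\subseteq Y$ has $\mu(Y')\ge n^{-\delta/2}$ and that $\beta(Y')$ lies in a coset of a subgroup $H\le\ZZ_q^s$. At least half of the $t\in R$ are \emph{good}, meaning that $L(t,\cdot)$ and $A(t,\cdot)$ agree on all but an $o(1)$-fraction of $Y'$. As $A$ takes only the values $0$ and $1$, each good $t$ satisfies
\[\bigl|\E_{y\in Y'}e^{2\pi iL(t,y)/q}\bigr|\ge\cos(\pi/q)-o(1)\ge1/3.\]
The good vertices with a given function $L(t,\cdot)|_{Y'}$ have measure less than $n^{-\delta}$. Otherwise they would have density $o(1)$ or $1-o(1)$ to a set containing half of $Y'$, contradicting Lemma~\ref{lem:rich}. So the good vertices give at least $n^{\delta/2}/(2q)$ distinct characters of $H$, each with Fourier coefficient at least $1/3$ in absolute value.

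By Parseval's identity, for any fixed $l$, a sum of $l$ independent values $\beta(y)$ with $y\in Y'$ takes some value with probability at least $n^{\delta/3}/|H|$. Fix $\varepsilon<\delta/12$ and apply Lemma~\ref{lem:inverse} with $l$ large in terms of $\varepsilon$. This gives $Y''\subseteq Y'$, of relative size at least $n^{-\varepsilon}$, such that $\beta(Y'')$ lies in a coset of a subgroup of size at most $n^{-\delta/4}|H|$.

Start with $Y'=Y$ and $|H|=q^s=n^{O(1)}$. If $\varepsilon$ is small enough, we can repeat this step until the subgroup has size less than $1$, which is absurd.
\end{proof}

A \emph{slot} consists of one tuple of length $j_0$ and one tuple of length $j(q)$ for each $3\le q\le j_0$. When proving Theorem~\ref{thm:exact}, we assume that its second alternative fails and include $q=2$ as well. Let $\ell=O(1)$ be the total length of a slot.

A vertex $t$ is \emph{flexible} for a thick family of one of these types if it is not exceptional in Lemma~\ref{lem:range}, nor in Lemma~\ref{lem:mod} for the relevant $q$ (if there is one). Suppose that $t$ is flexible for one family of each type, and let $P\subseteq\{0,\dots,\ell\}$ be the sumset of the corresponding sets $P(t,\F)$. Then
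\begin{equation}\label{eq:P}
\min P\le\ell/4,\qquad\max P\ge3\ell/4,\qquad\gcd(P-P)\le2,
\end{equation}
since the first tuple gives $\gcd(P-P)\le j_0$ and the others exclude $3,\dots,j_0$. In the setting of Theorem~\ref{thm:exact}, the gcd is $1$.

\begin{lem}\label{lem:sumset}
Let $g$ be large in terms of $\ell$, and let $P_1,\dots,P_g\subseteq\{0,\dots,\ell\}$ satisfy \eqref{eq:P}. For every integer $x$ with $|x-g\ell/2|\le g\ell/5$, the set $P_1+\dots+P_g$ contains $x$ or $x+1$. If all the gcds are $1$, it contains $x$.
\end{lem}

\begin{proof}
Let $g_0$ be a large constant. Some $g_0$ of the sets are equal, say to $P$. Their sumset contains all integers in one residue class modulo $\gcd(P-P)$ in an interval of length $\ell+2$. In the other sets, switch from the minimum to the maximum one set at a time. Their total moves from at most $g\ell/4$ to at least $3g\ell/4-O(1)$, in steps of size at most $\ell$. At some point, subtracting it from $x$ and from $x+1$ gives two points of that interval.
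\end{proof}

\section{Cells and an absorber}\label{sec:cells}

Fix the parameters
\[M=\lceil k^{0.1}\rceil,\qquad g=2\lceil k^{0.05}\rceil,\qquad b=11Mg\ell=\Theta(k^{0.15}).\]

\begin{lem}\label{lem:cells}
There are $p\in[\eta,1-\eta]$, sets $X,Y,Z\subseteq V$, and a set $W$ disjoint from them, such that the following hold.
\begin{enumerate}
\item $W$ induces a disjoint union of at least $k^{0.994}/b$ cliques of size $b$. It is complete to $X$ and has no edges to $Y$.
\item The sets $X$, $Y$ and $Z(W')=\{v\in Z:N(v)\cap W=W'\}$, for all $W'\subseteq W$, have measure $n^{-o(1)}$.
\item Every $v\in X\cup Y\cup Z$ has $d(v,X),d(v,Y)=p+o(1)$. If $Q$ is any of the sets in (2), then $d(v,Q)=p+o(1)$ for all but an $o(1)$-fraction of $v\in X$, and likewise of $v\in Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi(U,\Delta)$ be the maximum of $d(U_1,U_2)$ over $U_1,U_2\subseteq U$ of relative size at least $e^{-\Delta}$. Put $h=\lfloor\log\log\log n\rfloor$ and $\Delta_i=h^{-2i-2}\log n$. Start with $V_0=V$. Whenever possible, pass to $V_{i+1}\subseteq V_i$ of relative size at least $e^{-\Delta_i/2}$ with $\pi(V_{i+1},\Delta_{i+1})<\pi(V_i,\Delta_i)-1/h$. This stops at some $i\le h$.

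Let $\Delta=\Delta_i=(\log n)^{1-o(1)}$ and $p=\pi(V_i,\Delta)$. Call a subset of $V_i$ \emph{large} if its relative size is $e^{-o(\Delta)}$. Large sets have measure $n^{-o(1)}$, and $p\in[\eta,1-\eta]$ by Lemma~\ref{lem:rich}. We make two observations.

(a) \emph{If $U_1,U_2$ are large and $d(U_1,U_2)\ge p-o(1)$, then $d(v,U_2)=p+o(1)$ for all but an $o(1)$-fraction of $v\in U_1$.} Indeed, fewer than $e^{-\Delta}|V_i|$ vertices of $V_i$ have $d(v,U_2)>p$.

(b) \emph{Every large set has a large subset $U$ with $d(U,U)\ge p-o(1)$.} Since the process stopped, every large set contains a pair $U_1,U_1'$ of relative size at least $e^{-\Delta/h^2}$ and density at least $p-1/h$. By (a), most $v\in U_1'$ have $d(v,U_1)\ge p-o(1)$. Repeat inside the set of these $v$. In $h$ steps we get large sets $U_1,\dots,U_h$ with pairwise densities at least $p-o(1)$. Form $U$ by sampling $\lceil e^{-\Delta/h}\min_l|U_l|\rceil$ random vertices from each.

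By (a) and (b) there is a large set $U$ in which every vertex has $d(v,U)\ge p-o(1)$. We next choose a set $W_0$ of $\Theta(k^{0.995})$ vertices, inducing disjoint cliques of size $\lceil b\log k\rceil$, with the following property. For every $W'\subseteq W_0$, every adjacency pattern on $W'$ occurs on a fraction of $U$ between $\eta^{|W'|}$ and $(1-\eta)^{|W'|}$. This can be done one vertex at a time. The vertices with the required adjacencies to the earlier ones have measure $n^{-o(1)}$, and Fact~\ref{fact} excludes a set of measure at most $2\cdot3^{|W_0|}n^{-\delta}$.

Suppose that $U'\subseteq U$ contains at least half of $U$ and that $W'\subseteq W_0$ has size $\Omega(|W_0|)$. Then at least $(1-\eta)^{-|W'|}/4$ patterns on $W'$ each occur on at least $2^{-|W_0|}|U|/4$ vertices of $U'$. By the Sauer--Shelah lemma, $W'$ has a subset of size $\Omega(|W_0|)$ on which \emph{every} pattern occurs on a large subset of $U'$.

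Now use (b) to choose $X$ with $d(X,X)\ge p-o(1)$ among the vertices of $U$ complete to $W_0$. By (a), almost all $v\in U$ have $d(v,X)=p+o(1)$; let $U'$ be the set of these. Apply the previous paragraph to $U'$ and $W_0$ to obtain $W_1$. Use (b) to choose $Y$ among the vertices of $U'$ with no neighbours in $W_1$. Let $Z$ consist of those vertices of $U'$ with $d(v,Y)=p+o(1)$, which by (a) is almost all of them. Apply the previous paragraph again, to $Z$ and $W_1$.

The resulting subset of $W_0$ has at least $b$ vertices in a constant fraction of the cliques, so it contains a suitable $W$. Finally, delete $W$ from $X,Y,Z$, and delete from $X$ and $Y$ the $o(1)$-fraction of vertices which violate the first statement in (3). The second statement follows from (a).
\end{proof}

The next lemma will let us adjust the degrees of $b$ vertices by choosing a subset of $W$. Its main step is a simple case of a phenomenon discovered by Kashin~\cite{Kas}.

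\begin{lem}\label{lem:absorber}
There are sets $N_w\subseteq[b]$ for $w\in W$, an integer $a=O(k^{0.99})$ and a vector $c\in\{0,\dots,a\}^b$ with the following property. For every $x\in\ZZ^b$ with $\|x-c\|_\infty\le k^{0.91}$ and $\sum_i(x_i-c_i)$ even, there is $W^*\subseteq W$ of size $a$ such that
\[\sum_{w\in W^*}\one_{N_w}=x,\qquad\text{and}\qquad\deg(w,W^*)+|N_w|=b-1\ \text{ for all }w\in W^*.\]
Moreover, the sets $\{w:i\in N_w\}$ are distinct, nonempty, proper subsets of $W$.
\end{lem}

\begin{proof}
Let $u=b/2$. A subclique of size $s$ satisfies the degree condition if all its sets $N_w$ have size $b-s$. We build \emph{switches}, each offering two options with the same number of vertices. The \emph{effect} of a switch is the difference between the contributions of its options to $\sum\one_{N_w}$.

First, split a clique into $u$ pairs, take all $|N_w|=u$, and select one vertex from each pair. This gives $u$ switches, with arbitrary effects of the form $\one_P-\one_{P'}$ where $|P|=|P'|=u$. Second, we can choose between a whole clique and two subcliques of size $u$ carrying complementary sets. This has effect $u\one$. Third, we can choose between subcliques of sizes $u+1,u-1$ and subcliques of sizes $u,u$. This has an effect with coordinate sum $2$ and entries at most $b$ in absolute value. All these subcliques are placed in different cliques of $W$.

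We include the following switches, padding to fill whole cliques:
\begin{itemize}
\item $2\lceil k^{0.92}/u\rceil$ switches of the second kind, and $ub$ of the third kind;
\item $2b$ switches with effect $e_i-e_1$, for each $i\ge2$ (these ensure the last assertion);
\item two switches with effect $\chi_h$ for each $h\le m:=\lceil k^{0.99}\rceil$, where the $\chi_h\in\{-1,1\}^b$ are independent uniform vectors with coordinate sum zero.
\end{itemize}
This uses $O(k^{0.99}/b)$ cliques. Let $c$ correspond to the setting in which the switches of the third kind are off and, for each other effect, half of its switches are on.

Let $y$ be a unit vector with coordinate sum zero. Then $\E\langle\chi_h,y\rangle^2=b/(b-1)$. As in the coupling of \cite{KST}, we can generate $\chi_h$ from a random pairing of $[b]$ and independent signs, which gives $\E\langle\chi_h,y\rangle^4\le12$. So $\E|\langle\chi_h,y\rangle|\ge12^{-1/2}$. By Hoeffding's inequality, $\sum_h|\langle\chi_h,y\rangle|\ge m/4$ except with probability $e^{-\Omega(m/b)}$. Taking a net of size $e^{O(b\log b)}$, we can fix the $\chi_h$ so that this sum is at least $m/5$ for all such $y$. By duality, every vector with coordinate sum zero and Euclidean norm at most $m/5$ equals $\sum_h\alpha_h\chi_h$ for some $\alpha\in[-1,1]^m$.

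Given $x$, use the switches of the second and third kinds to reach the correct coordinate sum. The remaining error has norm $O(k^{0.91}\sqrt b)=o(m)$, so it equals some $\sum_h\alpha_h\chi_h$. Taking $\alpha$ to be an extreme point, at most $b$ of the $\alpha_h$ are not integers. Rounding them leaves an error with sum zero and entries at most $b$ in absolute value. The switches $e_i-e_1$ remove it.
\end{proof}

Let $Z_i=Z(\{w:i\in N_w\})$ for $i\in[b]$. We call the disjoint sets $X,Y,Z_1,\dots,Z_b$ \emph{cells}.

\section{A nearly regular set of generic vertices}\label{sec:process}

We now generate a random sequence of at most $2k$ vertices. Those drawn from $X\cup Y$ are the \emph{rows}, and form a sequence $T$. We also draw one vertex from each $Z_i$, and these form a sequence $B_0$. Repetitions are allowed for now, and a set of rows means a set of positions. We abandon the process if any statement below which holds with high probability fails. Put $r=\lceil k^{0.01}\rceil$ and $r_0=\lceil k^{0.005}\rceil$.

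\subsection{Genericity}

The $i$th vertex $x_i$ will be drawn with density $f_i/\int f_i\,d\mu$ with respect to $\mu$. The functions $f_i$ are specified by parameters which we choose adaptively, and we call the list of all parameters the \emph{plan}. At every stage the process will satisfy the following.
\begin{itemize}
\item[(G1)] There are at most $\exp(k\log^4k)$ possible plans.
\item[(G2)] For a fixed plan, $f_i(v)$ is a function of $v$ and the bits $A(v,x_{i'})$ with $i'<i$. Changing one bit multiplies it by at most $e^{\Lambda_i}$, where $\sum_i\Lambda_i=o(k)$.
\item[(G3)] In every outcome that the process can produce, $f_i/\int f_i\,d\mu\le n^{o(1)}$.
\end{itemize}
Call an event \emph{rare} if there is a set $J$ of at least $r_0$ positions such that, for each plan and each choice of the vertices outside $J$, the choices of $x_J$ for which the event holds have $\mu^J$-measure $n^{-\Omega(|J|)}$.

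\begin{lem}\label{lem:rare}
A rare event has probability at most $\exp(-k^{1.004})$.
\end{lem}

\begin{proof}
Fix a plan. For $i\notin J$, let $f_i'$ be $f_i$ with all the bits belonging to $J$ set to zero. By (G2),
\[f_i\Big/\!\int f_i\,d\mu\ \le\ e^{2\Lambda_i|J|}f_i'\Big/\!\int f'_i\,d\mu.\]
Consider the process which draws the vertices outside $J$ using the $f_i'$, and draws $x_J$ independently from $\mu^J$. In this process the event has probability $n^{-\Omega(|J|)}$. By the displayed inequality and (G3), each outcome with this plan is at most $n^{o(|J|)}$ times more likely in the real process. Now sum over plans, using (G1).
\end{proof}

In particular, we may take union bounds over $\exp(k\log^{O(1)}k)$ rare events.

\subsection{The first $k$ rows}

Start with a sequence $T_0$ of $k$ independent uniform vertices, $\lfloor pk\rfloor$ from $X$ and the rest from $Y$. Fix a sufficiently small constant $\beta\in(0,\eta)$. For some $\varepsilon=o(1)$ with $\varepsilon\ge1/\log k$, the following hold with probability $1-o(1)$.
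\begin{itemize}
\item[(B1)] $|\deg(t,T_0)-pk|\le\varepsilon k$ for all $t\in T_0$.
\item[(B2)] If $\nu$ is uniform on a cell, then $\sum_{t\in T_0}|\nu(N(t))-p|\le\varepsilon k$ and $\int|\deg(v,T_0)-pk|\,d\nu(v)\le\varepsilon k$.
\item[(B3)] For every $P\subseteq T_0$, the vertices whose neighbourhood in $T_0$ differs from $P$ in at most $6\beta k$ places have measure $n^{-\Omega(1)}$.
\end{itemize}
The first two follow from Lemma~\ref{lem:cells} and the bounded differences inequality. For (B3), take disjoint blocks of $L=\lfloor\delta\log n/(2\log(2/\eta))\rfloor$ rows which cover at least half of $T_0$. Exposing the rows in turn and using Fact~\ref{fact}, with high probability every pattern on every block has measure between $\eta^L$ and $(1-\eta)^L$. A vertex as in (B3) differs from $P$ in at most $12\beta L$ places on some block. For small $\beta$, such vertices have measure at most $ke^{-\eta L/2}$.

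\subsection{Tilting}

Put $\gamma=\sqrt\varepsilon$, $\Gamma=\gamma^{1/4}k$ and $\Lambda=\lceil(2+\log(1/\eta))/\beta\rceil$. Further rows will be drawn using functions of the form
\begin{equation}\label{eq:f}
f(v)=\frac{d\nu}{d\mu}(v)\exp\Bigl(\min\Bigl\{\lambda_0+\sum_{t\in T}\lambda_tA(t,v),\ \Gamma\Bigr\}-\Lambda|\deg(v,T)-D|\Bigr).
\end{equation}
Here $\nu$ is uniform on a cell, $T$ is the current sequence of rows, and $D\in[0,2k]$ is an integer. The parameters $|\lambda_0|\le5\Lambda k$ and $|\lambda_t|\le2\Lambda$ are multiples of $k^{-3}$.

\begin{lem}\label{lem:tilt}
At any given stage with $|T|=k+O(\gamma k)$, the following holds except with probability $o(1/k)$. Consider any cell, and any numbers $\tau_t=p+O(\gamma)$ for $t\in T$ whose sum $D$ is an integer. Then there is $f$ as in \eqref{eq:f}, with $\int f\,d\mu=1+o(1)$, such that a vertex $v$ drawn using $f$ satisfies
\begin{enumerate}
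\item $|\Pr(v\in N(t))-\tau_t|\le1/k$ for all but $2r$ rows $t$;
\item $\E|\deg(v,T)-D|=O(r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x(v)=\deg(v,T)-D$ and $\nu'=e^{-\Lambda|x|}\nu$. Among probability measures $\rho\le e^\Gamma\nu'$, choose one minimising
\[\int\log\frac{d\rho}{d\nu'}\,d\rho+2\Lambda\sum_{t\in T}|\rho(N(t))-\tau_t|.\]
By (B2), conditioning $\nu$ on $|x|\le\gamma^{1/2}k$ gives a feasible measure with value $O(\gamma^{1/2}k)$. By the minimax theorem and Lagrange multipliers, the minimiser has a density of the form \eqref{eq:f} with real parameters. Moreover $\lambda_t=2\Lambda$ if $\rho(N(t))<\tau_t$, and $\lambda_t=-2\Lambda$ if $\rho(N(t))>\tau_t$.

Let $y(v)=\lambda_0+\sum_t\lambda_tA(t,v)$. The bound on the minimum gives $\rho(y\ge\Gamma/2)=o(1)$. Together with $\rho(V)=1$, this also gives $|\lambda_0|\le5\Lambda k$. Round the parameters to get $f$; this changes the density by a factor $1+O(k^{-2})$.

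For a set $J$ of $r$ rows, let $u(v)$ be the number of non-neighbours of $v$ in $J$. Let $f^+$ and $y^+$ be the values that $f$ and $y$ would take if $v$ were adjacent to all of $J$. Consider two situations:
\begin{itemize}
\item[(i)] $\lambda_t=2\Lambda$ for all $t\in J$, and $\Omega=\{v:y^+(v)\le\Gamma\}$;
\item[(ii)] $\lambda_t\ge0$ for all $t\in J$, and $\Omega=\{v:\deg(v,T\setminus J)\le D-r\}$.
\end{itemize}
In both, $f\le e^{-\Lambda u}f^+$ on $\Omega$, and $F=f^+\one_\Omega\le n^{o(1)}$ does not depend on the rows in $J$.

\begin{claim*}
Except with probability $o(1/k)$, for all choices of the parameters and of $J$, in both situations the integral of $f$ over $\Omega\cap\{u\ge\beta r\}$ is at most $e^{-r}$.
\end{claim*}

To see this, go through the rows $t\in J$ in order, starting with the function $F$. Skip $t$ if it is exceptional in Fact~\ref{fact} for the current function, and otherwise multiply that function by $\one_{N(t)}$. The event that $r_0$ specified rows are the first to be skipped is rare, and there are $\exp(O(k\log k))$ such events in all. So we may assume that fewer than $r_0$ rows are skipped, giving
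\[\int_{u\le r_0}F\,d\mu\ge\eta^r\int F\,d\mu-rn^{-\delta/2}.\]
We always have $f^+\le e^{3\Lambda u}f$, so the left side is at most $2e^{3\Lambda r_0}$. Hence $\int F\,d\mu\le\eta^{-r}e^{o(r)}$, and the integral in the claim is at most $e^{-\Lambda\beta r}\eta^{-r}e^{o(r)}\le e^{-r}$. This proves the claim. Its mirror image, with adjacency and non-adjacency exchanged, holds by the same argument.

Suppose that $r$ rows have $\rho(N(t))<\tau_t$, and apply (i) to them. The complement of $\Omega$ has probability $o(1)$, so $\E u\le(\beta+o(1))r$. But $\E u\ge(1-p-o(1))r$, a contradiction. The opposite inequality is symmetric, and this proves (1). It follows that $|\E x|=O(r)$.

For (2), let $P=\{t:\lambda_t\ge0\}$, and suppose first that $|P|\ge D$. Split $P$ into blocks of size $r$ and a remainder, and apply (ii) to each block. Apart from an event of probability $O(ke^{-r})$, a vertex with $x\le-r$ has at most $\beta|T|+r$ non-neighbours in $P$. Its degree is at most $|P|$, so it has at most as many neighbours outside $P$. By (B3) and the bound $f\le n^{o(1)}$, we get $\Pr(x\le-r)\le k^{-2}$. If instead $|P|<D$, the mirror argument gives $\Pr(x\ge r)\le k^{-2}$. In either case one of the positive and negative parts of $x$ has mean $O(r)$, and therefore so does the other.
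\end{proof}

\subsection{Rounds}

Define the \emph{load} of a row $t$, and of $W$, by
\[d(t)=\deg(t,T)+a\one_X(t)+\omega(t),\qquad d(W)=|T\cap X|+b-1.\]
The \emph{offsets} $\omega(t)\in[0,b]$ are initially zero. We will declare a few rows \emph{inactive}, and maintain an interval containing $d(W)$ and the loads of all active rows. Write $E$ for its length and $z$ for its midpoint. By (B1) we can start with $E=3\varepsilon k$. In total we will add only $O(\gamma k)$ rows, so $z=p|T|+O(\gamma k)$ throughout.

Suppose that $E\ge k^{0.04}$. A \emph{round} adds $\sigma=\lceil E/10\rceil$ rows, all with a given integer offset $\omega^*$, as follows. Let $N=|T|$, let $\bar d$ be the average load of the active rows, and put $D_Y=\lfloor z\rfloor-\omega^*$ and $D_X=D_Y-a$. For each $Q\in\{X,Y\}$, apply Lemma~\ref{lem:tilt} to the cell $Q$ with
\[\tau_t=\frac{D_Q}{N}-\gamma\,\frac{d(t)-\bar d}{E}\]
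for active $t$, and $\tau_t=D_Q/N$ for inactive $t$. Define $\alpha=p+O(\gamma)$ by the equation
\[\alpha=\frac{D_Y-\alpha a}{N}-\gamma\,\frac{d(W)-\bar d}{E}.\]
Using the two functions from the lemma, draw $\lfloor\alpha\sigma\rfloor$ new rows from $X$ and the rest from $Y$, independently.

Declare inactive the at most $4r$ old rows which are exceptional in Lemma~\ref{lem:tilt}(1). By Hoeffding's inequality, the load of every other active old row, and the load of $W$, changes according to the affine map
\[d\ \longmapsto\ d+\sigma\Bigl(\frac{D_Y-\alpha a}{N}-\gamma\,\frac{d-\bar d}{E}\Bigr),\]
up to an error $O(\sqrt\sigma\log k)$. So these loads lie in an interval of length $(1-\gamma/20)E$, which contains $[z-E/4,z+E/4]$.

A new row from $Q$ has its load in this interval unless its number of neighbours among the old rows differs from $D_Q$ by more than $E/10$. By Lemma~\ref{lem:tilt}(2) and Markov's inequality, the expected number of such rows is $O(r)$, and by Chernoff's bound their actual number is $O(r)$. Declare them inactive. The round fails with probability $o(1/k)$.

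The whole process has three steps.

\emph{Step 1.} Run rounds with $\omega^*=0$ until $E<k^{0.04}$. This takes $O(\gamma^{-1}\log k)$ rounds and adds $O(\varepsilon k/\gamma)=O(\gamma k)$ rows. Split all the rows, by position, into \emph{groups} $T^1,\dots,T^M$ of size at most $2k^{0.9}$.

\emph{Step 2.} Let $D_i=d(W)-c_i$ for $i\in[b]$. Lemma~\ref{lem:tilt}, with all $\tau_t=D_i/|T|$, shows that an $e^{-o(k)}$-fraction of $Z_i$ has $|\deg(v,T)-D_i|=O(r)$. Draw the $i$th vertex of $B_0$ from $Z_i$ with probability proportional to $\exp(-k^{0.2}|\deg(v,T)-D_i|)$. With high probability, for all $i$, its degree into $T$ is within $k^{0.8}$ of $D_i$.

Split $B_0$, by position, into $11Mg$ slots. Assign $g$ slots to each group $T^i$, and let $B^i$ be their union. Let $B^0$ be the union of the remaining $10Mg$ slots. For $t\in T^i$, set
\[\omega(t)=\deg(t,B_0\setminus B^i)+|B^i|/2.\]
This increases $E$ by at most $b$.

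\emph{Step 3.} Run rounds with $\omega^*=|B^0|/2$ until again $E<k^{0.04}$. This adds $O(b/\gamma)\le k^{0.16}$ rows. They form a group $T^0$, to which we assign the slots in $B^0$.

There are $O(\log^2k)$ rounds, each described by one of $\exp(O(k\log k))$ choices of parameters, so (G1) holds. In (G2) we have $\Lambda_i=0$ for $T_0$, $\Lambda_i=3\Lambda$ for the $O(\gamma k)$ later rows, and $\Lambda_i=k^{0.2}$ for the $b$ vertices of $B_0$. Condition (G3) holds by construction. So the process succeeds with probability $1-o(1)$, and at most $k^{0.02}$ rows become inactive.

\section{Completing the proofs}\label{sec:finish}

We will replace each tuple of $B_0$ by another tuple from the same product of cells. First we check that there is enough freedom to do so.

\subsection{Large classes}

Call two $j$-tuples $S,S'$ from the same product of cells \emph{equivalent} if $\deg(t,S)=\deg(t,S')$ for all $t\in T$, and corresponding vertices of $S$ and $S'$ have the same degree into $T$. There are at most $(j+1)^{2k}(2k+1)^j\le n^{C_j-2}$ classes. Call a tuple \emph{stuck} if its class has measure less than $n^{1-C_j}$. The stuck tuples have total measure at most $1/n$, and they are determined by $T$. So the event that $r$ specified tuples of $B_0$ are stuck is rare. By Lemma~\ref{lem:rare}, we may assume that fewer than $r$ slots contain a stuck tuple. We leave these slots unchanged.

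\subsection{Deleting rigid rows}

Let $T'\subseteq T$, and let $S$ be a tuple of $B_0$ assigned to the group $T^i$. Define $\F(S,T')$ to be the family of tuples $S'$, from the same product of cells, such that
\begin{itemize}
\item $\deg(t,S')=\deg(t,S)$ for all $t\in T'\setminus T^i$;
\item the degrees into $T'\setminus T^i$ of corresponding vertices of $S$ and $S'$ differ by at most $3k^{0.9}$.
\end{itemize}
If $|T\setminus T'|\le k^{0.03}$, this family contains the class of $S$.

Call a row $t\in T'\cap T^i$ \emph{rigid} in $T'$ if it repeats another row of $T'$, or if the following happens for some $S$ assigned to $T^i$. By prescribing the values $\deg(t',S')$ for the rows $t'\in T'\cap T^i$ before $t$, one can obtain a thick subfamily of $\F(S,T')$ for which $t$ is not flexible. By Lemmas~\ref{lem:range} and~\ref{lem:mod}, a rigid row lies in a set which is determined by $B_0$ and the other rows of $T'$, and which has measure at most
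\[b(\ell+1)^{2k^{0.9}}\cdot3n^{-\delta/2}+2k/n\le n^{-\delta/3}.\]

Start with $T'$ equal to the set of active rows. While there is a rigid row, delete one. If there is none but $|T'\cap X|+b-1$ is odd, delete a row in $X$ and continue.

Suppose that $r$ rigid rows get deleted. Fix the set of inactive positions, and the positions deleted up to that time together with their order; there are $e^{O(k)}$ choices. Each of the $r$ rigid rows lies in a set of measure at most $n^{-\delta/3}$ which depends neither on itself nor on the rows deleted before it. Exposing these rows in reverse order shows that this event is rare. So we may assume that the procedure stops after at most $2r$ deletions.

Fix an outcome with all the above properties. The rows of $T'$ are distinct, none is rigid, and $|T\setminus T'|\le k^{0.03}$. Moreover,
\[D:=|T'\cap X|+b-1\]
is even.

\subsection{The exact correction}

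\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exact}]
For $t\in T'\cap T^i$, put
\[x_t=D-\deg(t,T')-a\one_X(t)-\deg(t,B_0\setminus B^i).\]
All active loads are within $k^{0.04}$ of $d(W)$. So if $i\ge1$, then $|x_t-|B^i|/2|=O(k^{0.04})$, whereas $|B^i|=\Theta(k^{0.05})$. If $i=0$, then $|x_t-|B^0|/2|\le|B^0|/10+O(k^{0.04})$, because $|B_0\setminus B^0|=|B^0|/10$. In both cases Lemma~\ref{lem:sumset} applies, even after we subtract the $O(r)$ contribution of the unchanged slots.

Fix $i$, and attach the family $\F(S,T')$ to each tuple $S$ in the other slots of $B^i$. Process the rows $t\in T'\cap T^i$ in order. Provided the current families are thick, $t$ is flexible for all of them, since it is not rigid. By \eqref{eq:P} and Lemma~\ref{lem:sumset}, we can choose one value from each $P(t,\F)$ so that their total, including the unchanged slots, is $x_t$ or $x_t+1$. In the setting of Theorem~\ref{thm:exact} we can make it $x_t$. Restrict each family to its chosen value.

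Each family starts with measure at least $n^{1-C_j}$, and shrinks in total by a factor no smaller than $\theta^{2k^{0.9}}=n^{-o(1)}$. So the families do stay thick. At the end, replace each tuple by any member of its family.

Doing this for all $i$ turns $B_0$ into a set $B=\{v_1,\dots,v_b\}$ with $v_l\in Z_l$. The replacements for one group do not affect the rows of $T'$ in other groups. Hence every $t\in T'$ satisfies
\[\deg(t,T'\cup B)+a\one_X(t)\in\{D,D+1\},\]
and in the setting of Theorem~\ref{thm:exact} the value is always $D$.

By Step 2 and the definition of $\F(S,T')$, we have $\deg(v_l,T'\cup B)=D-c_l+O(k^{0.9})$. Let $y_l=D-\deg(v_l,T'\cup B)$, and add $1$ to $y_1$ if $\sum_l(y_l-c_l)$ is odd. Apply Lemma~\ref{lem:absorber} to the vector $y$ to obtain $W^*$, and consider the subgraph induced by $T'\cup B\cup W^*$.

The set $W^*$ adds $a$ to the degree of each row in $X$, nothing to each row in $Y$, and $y_l$ to the degree of $v_l$. Each $w\in W^*$ has degree $|T'\cap X|+b-1=D$. So all degrees lie in $\{D,D+1\}$. The subgraph has at least $k-k^{0.03}$ vertices, which proves Theorem~\ref{thm:main}.

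In the setting of Theorem~\ref{thm:exact}, every vertex except possibly $v_1$ has degree $D$. Since $D$ is even and a graph cannot have exactly one vertex of odd degree, $v_1$ has degree $D$ as well.
\end{proof}

\section{Further directions of research}

\subsection{Parity}

The case of Conjecture~\ref{conj} left open by Theorem~\ref{thm:exact} is a real obstacle for our method. Take the vertices to be $n$ random vectors in $\mathbb F_2^{\lceil C\log n\rceil}$, adjacent when their inner product is $1$. Suppose that the rows outside a group span this space. Then fixing $\deg(t,S)$ for those rows fixes the sum of the vectors in $S$, and with it the parity of every other degree. In such a graph the parities must be arranged while the rows are being chosen, in a way that survives the deletions in Section~\ref{sec:finish}.

\subsection{Quantitative bounds}

We have not tracked how large $n$ must be in terms of $K_0$, and the gain over $\log n$ that our proof gives grows slowly. We know of no obstruction to a polynomial bound. It would already be interesting to replace $\omega(\log n)$ in Theorem~\ref{thm:main} by $\log^{1+c}n$ for some $c>0$.

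\subsection{Degree statistics}

For the number of edges in a random subset of a Ramsey graph, the point probabilities are known up to constant factors~\cite{KSSS}. One can ask for similar information about the whole degree sequence. For example, if $k$ is a large multiple of $\log n$, does every Ramsey graph have a large induced subgraph in which a random set of about $k$ vertices is almost regular with probability at least $k^{-O(k)}$?

\end{document}
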